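\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Eventual regularity for a semilinear Skyrme model]{Eventual regularity and soliton resolution for a semilinear Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 35B40, 35B65}
\keywords{Adkins--Nappi model; nonconcentration of energy; soliton resolution}

\begin{abstract}
We prove that every equivariant solution of the Adkins--Nappi model with bounded energy, smooth or not, decomposes at large times into a static soliton and a free wave. This was previously known under an a priori bound on a critical norm. For localized data of any size, solutions obeying the energy inequality become smooth inside a forward light cone, and their energy in a ball of radius $\rho$ is then $O(\rho^3)$, which is optimal. Whether singularities can form at earlier times remains open.
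\end{abstract}

\maketitle

\section{Introduction}

A soliton is a useful model of a particle only if it withstands large disturbances. This raises two questions about a classical field theory. Can the field develop a singularity? Does a disturbed soliton shed its excess energy and return to rest? When the energy is too weak to control short distances, the first question is often out of reach, and the second is studied under the assumption that the first has a favorable answer.

There is a famous example in which one can do better. Without deciding whether a viscous fluid can become singular, Leray \cite{Le} constructed global weak solutions and showed that they are all smooth after a finite time. We establish a theory of this kind for a wave equation from nuclear physics. The role of viscosity is played by the escape of radiation.

Pions are described at low energy by wave maps from $\R^{3+1}$ into $\mathbb{S}^3$. These maps can collapse in finite time \cite{Sha}, so a repulsive force is needed if their topological degree is to count stable particles. Skyrme \cite{Sk} supplied one by adding a quartic term to the action. For his model, in the equivariant class, both questions are now answered: Li \cite{Li} proved global regularity, and Jeong \cite{J} proved soliton resolution in the energy space. The latter proof rests on the fact that the Skyrme dynamics is subcritical near the origin.

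Adkins and Nappi \cite{AN} obtained the repulsion from the exchange of $\omega$ mesons instead. Their equation is semilinear, but it is supercritical at the origin. Geba and Rajeev conjectured that its smooth solutions are global. They proposed to show first that energy does not concentrate, and then that small energy implies regularity; the first step is the subject of \cite{GR1,GR2}. Small data were treated by Geba, Nakanishi, and Rajeev \cite{GNR}. For large data, Lawrie \cite{L} in degree zero, and Lawrie and Rodriguez \cite{LR} in every degree, proved relaxation to the static soliton, provided that a critical Sobolev norm of the solution stays bounded.

It is not clear that such a bound should hold. At short distances the model reduces to the radial defocusing quintic wave equation in five space dimensions. Smooth real solutions of the defocusing quintic equation can blow up in dimension seven, by the work of Cadiot, Ionescu, and Palasek \cite{CIP}. In dimension five they can blow up for all large odd powers, by the work of Shao, Wei, and Zhang \cite{SWZ}. Neither result covers our case, but they make it desirable to have a description of the dynamics that does not depend on global regularity.

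This article gives such a description. Whatever happens at the origin, the solution settles to the static soliton, and under the natural energy inequality all of its singularities are created in a bounded interval of time. We also prove a scale-invariant form of the second step in the program of Geba and Rajeev. We neither prove nor disprove their conjecture.

\section{Main results}

For an equivariant map with polar angle $u=u(t,r)$, the massless $\omega$ field can be eliminated \cite{GR2,LR}. What remains is
\begin{equation}\label{main}
u_{tt}-u_{rr}-\frac2r u_r+\frac{\sin 2u}{r^2}+\frac{B(u)B'(u)}{r^4}=0,\qquad B(u)=u-\sin u\cos u.
\end{equation}
The energy in the ball of radius $\rho$ is
\[
E(t,\rho)=\int_0^\rho\Big[\frac{r^2}{2}(u_t^2+u_r^2)+\Phi\Big]dr,\qquad \Phi=\sin^2u+\frac{B(u)^2}{2r^2},
\]
and $\En[u](t)=E(t,\infty)$ is the total energy. Data $(u_0,u_1)$ of finite energy satisfy $u_0(0)=0$ and $u_0(\infty)=n\pi$, where $n\in\mathbb{Z}$ is the degree. We use three notions of solution.
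\begin{itemize}
\item A \emph{finite-energy solution} solves \eqref{main} in the sense of distributions for $t>0$, $r>0$, and satisfies
\[
(u,u_t)\in C\big([0,\infty);(H^1_\loc\times L^2_\loc)(0,\infty)\big),\qquad \sup_{t\ge0}\En[u](t)<\infty.
\]
Nothing else is required at the axis $r=0$.
\item It is \emph{admissible} if $\En[u](t)\le\En[u](s)$ for $s=0$ and almost every $s>0$, and for all $t\ge s$.
\item A \emph{classical solution} on $[0,T^*)$ is one of finite energy for which $u/r$ is a smooth radial function on $[0,T^*)\times\R^5$. Its energy is conserved.
\end{itemize}
Proposition \ref{exist} shows that all data of finite energy launch an admissible solution, and that every classical solution can be continued as one.

We rely on the following result \cite[Theorem 2.1]{LR} (see \cite{L} for $n=0$). For each $n$, equation \eqref{main} has exactly one static solution $Q_n$ with $Q_n(0)=0$ and $Q_n(\infty)=n\pi$. Here $Q_0=0$ and $Q_{-n}=-Q_n$, while for $n\ge1$
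\begin{equation}\label{Q}
Q_n=b_nr+O(r^3)\quad(r\to0),\qquad Q_n=n\pi+O(r^{-2})\quad(r\to\infty),
\end{equation}
with $b_n>0$ and with the corresponding bounds for derivatives.

Our first result holds with no regularity assumption and no energy inequality.

\begin{theorem}\label{T1}
Let $u$ be a finite-energy solution of degree $n$.

\textup{(i)} For all $t_0$ outside a countable set,
\begin{equation}\label{nc}
\lim_{(t,\rho)\to(t_0,0)}E(t,\rho)=0.
\end{equation}
As $t\to\infty$, $E(t,\rho)$ converges to the energy of $Q_n$ in the same ball, which is $O(\rho^3)$.

\textup{(ii)} There is a finite-energy solution $\varphi$ of $\varphi_{tt}-\varphi_{rr}-\frac2r\varphi_r+\frac2{r^2}\varphi=0$ such that
\begin{equation}\label{res}
\lim_{t\to\infty}\int_0^\infty\big[(u_t-\varphi_t)^2+(u_r-Q_n'-\varphi_r)^2\big]r^2\,dr=0.
\end{equation}
Moreover, $\En[u](t)$ converges to the sum of $\En[Q_n]$ and the energy of $\varphi$.
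\end{theorem}

With the energy inequality, the bound on the local energy becomes uniform in the radius, and regularity follows.

\begin{theorem}\label{T2}
Let $u$ be an admissible solution. Assume that, for $r>R$, its data are smooth and $(ru_1)'+(ru_0)''$ is bounded. Then there are $T$ and $C$ such that
\begin{equation}\label{rate}
E(t,\rho)\le C\rho^3\qquad\text{for all }t\ge T,\ \rho>0,
\end{equation}
and $u/r$ is smooth in the cone $\{t-r>T\}\subset\R^{1+5}$, axis included.

If $(u_0,u_1)=(n\pi,0)$ for $r>R$, then $C$ and $T-R$ can be chosen to depend only on an upper bound for the initial energy.
\end{theorem}

The data may be arbitrarily large and rough in $\{r<R\}$. By \eqref{Q}, the exponent in \eqref{rate} cannot be increased. Our last result concerns a first singularity.

\begin{theorem}\label{T3}
There is an absolute constant $\varepsilon_0>0$ with the following property. If $u$ is a classical solution on $[0,T^*)$, with $T^*<\infty$, and
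\[
\limsup_{t\to T^*-}\frac{E(t,T^*-t)}{(T^*-t)^2}<\varepsilon_0,
\]
then $u/r$ extends smoothly to a neighborhood of $(T^*,0)$. In particular, $E(t,T^*-t)=O((T^*-t)^3)$.
\end{theorem}

The closest earlier result for large data is the following.

\begin{theorem}[\cite{L,LR}]\label{TLR}
If $(u-Q_n,u_t)$ stays bounded in $(\dot H^2\times\dot H^1)\cap(\dot H^1\times L^2)(\R^3)$ on its maximal forward interval of existence, then $u$ is global and scatters to $Q_n$ in that space.
\end{theorem}

\begin{remark}
Conjecture 1 of \cite{LR} asserts that smooth localized data give global smooth solutions, and that these satisfy \eqref{res}. Theorem \ref{T1} proves the second assertion for every global solution, and for every continuation past a singularity. Theorem \ref{T2} confines any failure of the first assertion to a time interval determined by the energy and the support of the data. Unlike Theorem \ref{TLR}, our results do not exclude a singularity in that interval, and the convergence is in the energy norm. We do not prove uniqueness of admissible solutions.
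\end{remark}

\begin{remark}
The main theorem of \cite{GR2} states that $E(t,T^*-t)\to0$ at a first singularity. In the arXiv version, the final step integrates the identity for the multiplier $u_t+\frac12(u_r+u/r)$ over a region having the singular point as a vertex. This multiplier is the average of $u_t$ and $u_t+u_r+u/r$. The identity therefore contains a vertex term equal to half of the limit in question, and we were unable to justify omitting it. We do not use that theorem, and we do not recover it: a first singular time could belong to the exceptional set in \eqref{nc}.
\end{remark}

The multipliers of Section 3 are of Morawetz type. Their use in \eqref{main} goes back to \cite{GR1,GR2}, and the splitting into inward and outward energies follows Shen \cite{Shen}. The main new ingredient is in Section 4. We show that the energy in a small ball, however large it is initially, is soon controlled by a single quantity measuring the incoming wave. That quantity is the second radiation operator of Bayliss and Turkel \cite{BT}, and the estimate is in the spirit of Morawetz's exponential decay theorem \cite{M}. Section 5 treats the exterior region by a version of the channels of energy method \cite{DKM,KLS,LR}. As in \cite{J}, compactness is obtained directly, without a profile decomposition.

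\section{Notation, null identities, and basic estimates}

We write $X\lesssim X'$ for $X\le CX'$. The constant is absolute in Section 4. Elsewhere it may depend on a bound for the energy.

For data of finite energy, $\int|B(u)u_r|\,dr\le\En$. The primitive $\frac12(u^2-\sin^2u)$ of $B$ is an increasing function of $|u|$, and $\int B^2r^{-2}dr<\infty$. Hence $u(0+)=0$ and $u^2\le2\En+1$. By the Cauchy--Schwarz inequality $u$ has a limit at infinity, which lies in $\pi\mathbb{Z}$ because $\sin u\in L^2$. Thus
\begin{equation}\label{pt}
|u|\lesssim1,\qquad |u-n\pi|\lesssim r^{-1/2},
\end{equation}
and the degree of a finite-energy solution does not depend on time.

Set $w=ru$, $\partial_\pm=\partial_t\pm\partial_r$, and $w_\pm=\partial_\pm w$. Then \eqref{main} reads
\begin{equation}\label{null}
\partial_-w_+=\partial_+w_-=-F,\qquad F=\frac{\sin2u}{r}+\frac{BB'}{r^3}.
\end{equation}
For $r>0$ the function $F$ is continuous. Locally, $w_\pm$ is therefore an $L^2$ function of $t\pm r$ plus a continuous function. In particular, $w_\pm$ has $L^2_\loc$ traces on the lines $r=\text{const}$, and we may multiply \eqref{null} by $w_\pm$. This gives, for $r>0$,
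\begin{equation}\label{io}
\partial_-\big(\tfrac12w_+^2\big)+\partial_+\Phi=-M,\qquad \partial_+\big(\tfrac12w_-^2\big)+\partial_-\Phi=M,
\end{equation}
where
\[
M=\frac{u\sin2u}{r}+\frac{B^2+uBB'}{r^3}.
\]
The sum of the identities \eqref{io} is the conservation of energy away from the axis.

There is an absolute constant $r_*\in(0,1]$ such that
\begin{equation}\label{pos}
rM\ge\tfrac32\Phi,\qquad \Phi\ge\tfrac34u^2\qquad(0<r\le r_*,\ u\in\R).
\end{equation}
Indeed, $uBB'\ge0$ always. For small $|u|$ we have $u\sin2u\ge\frac32\sin^2u$ and $\sin^2u\ge\frac34u^2$. For the remaining values $B^2\gtrsim u^2$, so the terms containing $B^2/r^2$ dominate when $r$ is small.

It is convenient to use also
\[
A(t,\rho)=\int_0^\rho\big[\tfrac12(w_t^2+w_r^2)+\Phi\big]dr=E(t,\rho)+\tfrac12\rho\,u(t,\rho)^2.
\]
By \eqref{pos} and $w(t,0)=0$,
\begin{equation}\label{AE}
E\le A\le3E,\qquad w(t,\rho)^2\le2\rho A(t,\rho)\qquad(\rho\le r_*).
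\end{equation}
By Fatou's lemma, $E$ and $A$ are lower semicontinuous in $t$.

The difference of the identities \eqref{io} yields, for $\rho\le r_*$ and Lipschitz $b\ge0$ with $b(0)=0$,
\begin{equation}\label{mor}
\begin{aligned}
\frac{d}{dt}\int_0^\rho b\,w_tw_r\,dr={}&b\big[\tfrac12(w_t^2+w_r^2)-\Phi\big]_{r=\rho}\\
&-\int_0^\rho\Big(b'\big[\tfrac12(w_t^2+w_r^2)-\Phi\big]+bM\Big)dr.
\end{aligned}
\end{equation}
There is no contribution from the axis. Since the energy density is integrable, its integral over a bounded time interval on the line $r=\delta$ is $o(1/\delta)$ along a sequence $\delta\to0$, whereas $b(\delta)=O(\delta)$.

Next, let $0\le\lambda\le1/(4\rho)$, $g=e^{\lambda(t+r)}$, and $b=\min\{r/\epsilon,1\}$. The first identity in \eqref{io} gives
\[
\partial_t\big[bg(\tfrac12w_+^2+\Phi)\big]-\partial_r\big[bg(\tfrac12w_+^2-\Phi)\big]=-b'g(\tfrac12w_+^2-\Phi)-bg(M-2\lambda\Phi).
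\]
For $r\le\rho$ the right side is nonpositive, because $M-2\lambda\Phi\ge\Phi/r$ and $0\le b'\le b/r$. Integrating and letting $\epsilon\to0$, we obtain:

\begin{prop}\label{inout}
For every finite-energy solution, $\rho\le r_*$, $0\le\lambda\le1/(4\rho)$, and $0\le t_1\le t_2$,
\[
\Big[\int_0^\rho e^{\lambda(t+r)}(\tfrac12w_+^2+\Phi)\,dr\Big]_{t=t_1}^{t=t_2}\le\frac12\int_{t_1}^{t_2}e^{\lambda(t+\rho)}w_+(t,\rho)^2\,dt.
\]
The same inequality with time reversed holds for $w_-$.
\end{prop}

Taking $\lambda=0$, we see that each function $\int_0^\rho(\frac12w_\pm^2+\Phi)\,dr$ is the sum of a monotone and a continuous function of $t$. Their average $A(\cdot,\rho)$ is thus continuous outside a countable set. Since $A(t,\rho)-A(t,\epsilon)$ is always continuous, at a point $t_0$ of continuity we have $A(t,\epsilon)\to A(t_0,\epsilon)$ as $t\to t_0$, for every $\epsilon\le\rho$. This proves \eqref{nc}.

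Now take $\lambda=1/(4\rho)$, and use the estimate for $w_+$ on $[t-a,t]$ and the one for $w_-$ on $[t,t+a]$. For $t\ge a$ this gives
\begin{equation}\label{axis}
A(t,\rho)\lesssim e^{-a/(4\rho)}+\int_{-a}^{a}e^{-|s|/(4\rho)}(w_t^2+w_r^2)(t+s,\rho)\,ds.
\end{equation}

For admissible solutions we can say more. Subtracting the exact energy balance in an exterior region from the energy inequality, we get
\begin{equation}\label{lei}
\frac{d}{dt}A(t,\rho)\le(w_tw_r)(t,\rho)
\end{equation}
in the sense of distributions. In the same way, since the flux through a light cone has a sign, for almost every $s$ we have
\begin{equation}\label{cone}
E(t,r)\le E(s,\rho)\qquad\text{whenever }t\ge s,\ 0<r\le\rho-(t-s).
\end{equation}

We close the section with a variant of the classical construction of weak solutions \cite{St}.

\begin{prop}\label{exist}
All data of finite energy give rise to an admissible solution. Every classical solution on $[0,T^*)$ extends to an admissible solution.
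\end{prop}

\begin{proof}
Multiply the data by $\chi(kr)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on $[0,1]$, and $\chi=1$ on $[2,\infty)$. The energies converge to the original one, which we call $\En_0$. Solve \eqref{null} for $r\ge1/k$ with $w(t,1/k)=0$. There $F$ is smooth and grows at most linearly in $w$, so d'Alembert's formula gives a global solution $u^k$ with conserved energy. Extend it by zero to $r<1/k$.

A subsequence converges locally uniformly in $\{r>0\}$ to a solution $u$ with the given data and with $\En[u](t)\le\En_0$. It is continuous in $H^1_\loc\times L^2_\loc$ by \eqref{null}, and it equals $u^k$ for $r-t>2/k$.

Apply \eqref{mor} to $u^k$, with $\rho=r_*$ and with $b$ equal to $\min\{r/\epsilon,1\}$ on $[0,r_*/2]$ and decreasing linearly to zero at $r_*$. The additional boundary term $-\frac12bw_r^2$ at $r=1/k$ has a favorable sign. By \eqref{pos},
\begin{equation}\label{avg}
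\int_0^T E[u^k](t,\epsilon)\,dt\lesssim(1+T)\,\epsilon.
\end{equation}
Integration of \eqref{null} along characteristics shows that, locally uniformly in $\{r>0\}$,
\[
w_+^k-w_+=o(1),\qquad w_-^k-w_-=\gamma_k(t-r)+o(1),
\]
where $\gamma_k\rightharpoonup0$ in $L^2_\loc(\R)$ and $\gamma_k=0$ on $(-\infty,-2/k)$. Along a further subsequence, $\frac14\gamma_k^2$ converges weakly to a measure $\nu\ge0$. As a distribution in $t$, the energy of $u^k$ in $\{r>\epsilon\}$ then converges to that of $u$ plus $\nu((-\infty,t-\epsilon))$. Letting $\epsilon\to0$ and using \eqref{avg}, we find
\[
\En[u](t)+\nu((-\infty,t))=\En_0\qquad\text{for a.e. }t.
\]
Together with lower semicontinuity, this shows that $u$ is admissible.

Finally, by \eqref{pt} and \eqref{null}, a classical solution converges in $H^1_\loc\times L^2_\loc$ as $t\to T^*$. The limit has energy at most $\En_0$, and we restart from it.
\end{proof}

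\section{Local energy arguments}

Throughout this section $u$ is admissible. We measure the incoming wave by
\[
Y=\partial_tw_++\frac{w_+}{r}+\frac{w}{r^2},
\]
understood as a distribution in $t$ on each line $r=\text{const}$. Let
\[
f=\frac{2w}{r^2}-F=\frac{2B}{r}-\frac{BB'}{r^3}
\]
be the nonlinear part of the force. From \eqref{null} we have
\begin{gather*}
\partial_-\partial_tw_+=-\frac{2w_t}{r^2}+f_t,\qquad \partial_-\frac{w}{r^2}=\frac{w_-}{r^2}+\frac{2w}{r^3},\\
\partial_-\frac{w_+}{r}=\frac{w_+}{r^2}-\frac{2w}{r^3}+\frac fr.
\end{gather*}
The linear terms cancel in the sum, and we arrive at
\begin{equation}\label{Y}
\partial_-\big(Y-\tfrac12f\big)=\tfrac12\partial_+f+\frac fr.
\end{equation}
The right side does not contain the outgoing derivative $w_-$. Since $|B|\lesssim|u|^3$, $|B'|\lesssim u^2$, $|B''|\lesssim|u|$, and $r\partial_+u=w_+-u$,
\begin{equation}\label{fb}
|f|+r|\partial_+f|\lesssim\Big(\frac{u^2}{r}+\frac{u^4}{r^3}\Big)(|u|+|w_+|).
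\end{equation}

For $\rho\le r_*$ and an open interval $W\subset(\rho,\infty)$ of values of $\sigma=t+r$, define
\[
\alpha(\rho,W)=\rho^{-1}\sup_{\sigma\in W}E(\sigma-\rho,\rho)^{1/2},\qquad \beta(\rho,W)=\rho^{1/2}\|Y(\cdot-\rho,\rho)\|_{L^\infty(W)}.
\]
Both are normalized according to the scaling of the quintic equation. Since $W$ is open, \eqref{cone} gives
\begin{equation}\label{Ein}
E(t,r)\le\alpha(\rho,W)^2\rho^2\qquad(0<r\le\rho,\ t+r\in W).
\end{equation}
In particular, $\alpha(\rho/2,W)\le2\alpha(\rho,W)$.

\begin{lemma}\label{step}
There are absolute constants $c>0$ and $C_1\ge1$ with the following property. Let $|W|\ge\rho$, and suppose that $\alpha=\alpha(\rho,W)$ and $\beta=\beta(\rho,W)$ are finite. If $W'$ is obtained from $W$ by removing an initial segment of length $N\rho$, then
\begin{equation}\label{s1}
\alpha(\rho,W')\le C_1e^{-cN}(\alpha+\alpha^5)+C_1\beta.
\end{equation}
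If $\alpha\le1$, then also
\begin{equation}\label{s2}
\beta(\rho/2,W)\le2^{-1/2}\beta+C_1\alpha^2(\alpha+\beta).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal R=\{\rho/2\le r\le\rho,\ t+r\in W\}$. By \eqref{AE} and \eqref{Ein},
\begin{equation}\label{uR}
|u|\lesssim\alpha\rho^{1/2},\qquad |F|\lesssim(\alpha+\alpha^5)\rho^{-1/2}\qquad\text{in }\mathcal R.
\end{equation}
We claim that
\begin{equation}\label{wR}
|w_+|\lesssim(\alpha+\alpha^5+\beta)\rho^{1/2}\qquad\text{in }\mathcal R.
\end{equation}
Take any interval $[\sigma_0,\sigma_0+\rho/2]\subset W$. At time $\sigma_0-\rho/2$, the corresponding incoming rays fill $\rho/2\le r\le\rho$, where $\int w_+^2dr\lesssim\alpha^2\rho^2$. By \eqref{null} and \eqref{uR}, one of these rays meets $r=\rho$ at a point where $|w_+|\lesssim(\alpha+\alpha^5)\rho^{1/2}$. On $r=\rho$, the definition of $Y$ gives
\[
|\partial_tw_++w_+/\rho|\lesssim(\alpha+\beta)\rho^{-1/2}.
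\]
This extends the bound \eqref{wR} to the whole interval on $r=\rho$, and \eqref{null} carries it into $\mathcal R$.

If $\alpha\le1$, then \eqref{fb}, \eqref{uR}, and \eqref{wR} give $|f|+r|\partial_+f|\lesssim\alpha^2(\alpha+\beta)\rho^{-1/2}$ in $\mathcal R$. Integrating \eqref{Y} across $\mathcal R$ proves \eqref{s2}.

To prove \eqref{s1}, replace $(t,r)$ by $(t/\rho,r/\rho)$, leaving $w$ unchanged. This multiplies $A$, $w_+$, $Y$, and $\Phi$ by $\rho$, $\rho$, $\rho^2$, and $\rho^2$, respectively. The inequality $rM\ge\frac32\Phi$ is preserved, and $\Phi\ge\frac34w^2$ at $r=1$. Let
\[
A=A(t,1),\qquad P=\int_0^1r\,w_tw_r\,dr,
\]
so that $|P|\le A$. Evaluate all other functions at $r=1$, and put $m=w_++w$ and $p=w_r+w$. Then
\[
w_t=m-p,\qquad w_r=p-w,\qquad \partial_tw_+=Y-m.
\]
The energy inequality \eqref{lei}, the identity \eqref{mor} with $b=r$, and direct differentiation give, in turn,
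\begin{align*}
2A'&\le2mp-2mw-2p^2+2pw,\\
P'&\le\tfrac12m^2-mp+p^2-pw-\tfrac14w^2-\tfrac12A,\\
\big(\tfrac32w^2+2ww_++\tfrac32w_+^2\big)'&=-m^2+2mw-2mp-pw+(3m-w)Y.
\end{align*}
The functional
\[
\mathcal F=2A+P+\tfrac32w^2+2ww_++\tfrac32w_+^2
\]
is comparable to $A+w^2+w_+^2$. Adding the three relations, we obtain
\[
\mathcal F'\le-\big(\tfrac12m+p\big)^2-\tfrac14(m^2+w^2)-\tfrac12A+(3m-w)Y\le-2c\mathcal F+CY^2
\]
in the sense of distributions.

In the rescaled variables $Y^2\le\rho^3\beta^2$, and $\mathcal F\lesssim\rho^3(\alpha+\alpha^5+\beta)^2$ by \eqref{wR}. Gronwall's inequality and a return to the original variables give
\[
E(t,\rho)\lesssim\rho^2\big[e^{-2cN}(\alpha+\alpha^5)^2+\beta^2\big]
\]
for almost every $t$ with $t+\rho\in W'$. By lower semicontinuity this holds for every such $t$, which is \eqref{s1}.
\end{proof}

Iterating the lemma leads to a regularity criterion in which the energy need not be small. Its size only affects a logarithmic waiting time.

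\begin{prop}\label{crit}
There are absolute constants $\eta_0\in(0,1)$ and $C_0\ge1$ with the following property. Let $\rho\le r_*$ and $W=(\sigma_1,\sigma_2)\subset(\rho,\infty)$, and suppose that $\beta(\rho,W)\le\eta$ for some $\eta\in(0,\eta_0]$. Then
\[
E(t,r)\le C_0\frac{\eta^2}{\rho}r^3,\qquad u(t,r)^2\le C_0\frac{\eta^2}{\rho}r^2
\]
whenever $0<r\le\rho$ and
\[
\sigma_1+C_0\rho\log\Big(2+\frac{\alpha(\rho,W)}{\eta}\Big)<t+r<\sigma_2.
\]
\end{prop}

\begin{proof}
By \eqref{s1}, removing from $W$ an initial segment of length $C\rho\log(2+\alpha(\rho,W)/\eta)$ leaves an interval $W_0$ with $\alpha(\rho,W_0)\le2C_1\eta$. Let $\rho_j=2^{-j}\rho$, and fix $N$ with $12\sqrt2\,C_1e^{-cN}\le1$. Obtain $W_{j+1}$ from $W_j$ by removing an initial segment of length $N\rho_{j+1}$. If $C_0$ is large and the asserted range of $t+r$ is nonempty, then each $W_j$ contains that range and has length at least $\rho$.

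We show by induction that $\alpha_j=\alpha(\rho_j,W_j)$ and $\beta_j=\beta(\rho_j,W_j)$ satisfy
\[
\alpha_j\le3C_1\eta\,2^{-j/2},\qquad \beta_j\le(2-2^{-j})\,\eta\,2^{-j/2}.
\]
This is true for $j=0$. Assume it for $j$. If $\eta_0$ is small, then $2\alpha_j\le1$, and \eqref{s2} gives
\begin{align*}
\beta(\rho_{j+1},W_j)&\le(2-2^{-j})\,\eta\,2^{-(j+1)/2}+C\eta^32^{-3j/2}\\
&\le(2-2^{-j-1})\,\eta\,2^{-(j+1)/2}.
\end{align*}
Since $\alpha(\rho_{j+1},W_j)\le2\alpha_j\le1$, estimate \eqref{s1} at radius $\rho_{j+1}$ yields
\[
\alpha_{j+1}\le4C_1e^{-cN}\alpha_j+2C_1\eta\,2^{-(j+1)/2}\le3C_1\eta\,2^{-(j+1)/2}.
\]
This closes the induction. For $\rho_{j+1}<r\le\rho_j$, the conclusions now follow from \eqref{Ein} and \eqref{AE}.
\end{proof}

It remains to pass from the bound $|u|\lesssim r$ to smoothness.

\begin{lemma}\label{smooth}
Suppose that the data are smooth for $r>R\ge0$. Then all the derivatives $\partial_+^kw$ are continuous in $\{r>0,\ t+r>R\}$. If, in addition, $I\subset(R,\infty)$ is an open interval and $u/r$ is bounded near each point of $I\times\{0\}$, then $u/r$ is smooth in
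\[
\Omega=\{(t,x)\in\R^{1+5}:\ t-|x|\in I\}.
\]
\end{lemma}

\begin{proof}
The solution is smooth for $r-t>R$, by the one-dimensional theory. Every incoming ray with $t+r>R$ starts in that region. The first assertion follows by induction on $k$, upon integrating $\partial_-\partial_+^{k+1}w=-\partial_+^kF$ along these rays.

The function $v=u/r$ is locally bounded in $\Omega$, and for $r=|x|>0$ it solves
\[
v_{tt}-\Delta_xv=\mathcal N(x,v):=\frac{2B(rv)}{r^3}-\frac{B(rv)B'(rv)}{r^5}.
\]
The equation holds across the axis, which has codimension five. Also, $\mathcal N$ is smooth, because $B(s)/s^3$ and $B(s)B'(s)/s^5$ are even entire functions.

Away from the axis, the rotation fields annihilate $v$, and all the $\partial_+^kv$ are continuous. Hence the wave front set of $v$ there contains only multiples of $d(t-r)$.

Suppose that $v\in H^s_\loc(\Omega)$ for an integer $s\ge0$. Then $\mathcal N(x,v)\in H^s_\loc(\Omega)$ by the Moser estimates, and $v$ is microlocally in $H^{s+2}$ off the characteristic set. H\"ormander's theorem \cite[Theorem 26.1.4]{H} states that, when $\Box v\in H^s_\loc$, microlocal $H^{s+1}$ regularity at one point of a connected piece of null bicharacteristic holds on all of it.

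The only null covectors left to consider lie over the axis or belong to outgoing radial rays. Followed backward, the corresponding ray stays in $\Omega$ and crosses the axis at a time in $I$. It then becomes an incoming ray, which remains in $\Omega$ for a while because $I$ is open. There $v$ is microlocally smooth. Hence $v\in H^{s+1}_\loc(\Omega)$, and induction on $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Extend $u$ by Proposition \ref{exist}. Put $N=2C_0$ and $W_\rho=(T^*-N\rho,T^*)$. For all small $\rho$, the hypothesis gives
\[
\alpha(\rho,W_\rho)\le\kappa:=(N+1)\varepsilon_0^{1/2}.
\]
The numbers $\beta(\rho,W_\rho)$ are finite, since $u$ is classical before $T^*$. As $W_{\rho/2}\subset W_\rho$, estimate \eqref{s2} gives
\[
\beta(\rho/2,W_{\rho/2})\le(2^{-1/2}+C_1\kappa^2)\,\beta(\rho,W_\rho)+C_1\kappa^3.
\]
If $\varepsilon_0$ is small, iteration produces a radius $\rho$ for which $\alpha(\rho,W_\rho)$ and $\beta(\rho,W_\rho)$ are both at most $\eta_0/2$.

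The functions $E(\cdot,\rho)$ and $Y(\cdot,\rho)$ are continuous near $t=T^*-\rho$. So $\alpha$ and $\beta$ are at most $\eta_0$ on $(T^*-N\rho,T^*+\delta)$ for some $\delta>0$. Since $C_0\log3<N$, Proposition \ref{crit} with $\eta=\eta_0$ bounds $u/r$ near $(T^*,0)$. Lemma \ref{smooth} finishes the proof.
\end{proof}

\section{Exterior energy arguments}

Let $u$ be a finite-energy solution of degree $n$, and set
\[
\phi=u-n\pi,\qquad z=r\phi_r+2\phi,\qquad J=\int_r^\infty\phi_t\,ds,\qquad \zeta=r\phi_t-J.
\]
Then $|J|\lesssim r^{-1/2}$. We have the pointwise identities
\[
z^2=r^2\phi_r^2+2\phi^2+2(r\phi^2)_r,\qquad \zeta^2=r^2\phi_t^2+(rJ^2)_r.
\]
With $Z_\pm=\zeta\pm z$, they give for $L>0$
\begin{equation}\label{iso}
\begin{aligned}
\int_L^\infty(r^2\phi_t^2+r^2\phi_r^2+2\phi^2)\,dr={}&\frac12\int_L^\infty(Z_+^2+Z_-^2)\,dr\\
&+2L\phi(L)^2+LJ(L)^2.
\end{aligned}
\end{equation}
This identity holds for any pair $(\phi,\phi_t)$ with finite left side. In particular, $\|Z_\pm(t)\|_{L^2(0,\infty)}\lesssim1$.

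Equation \eqref{main} becomes
\begin{equation}\label{far}
\phi_{tt}=\Big(\frac zr\Big)_r+\frac{f_n}{r},\qquad f_n=\frac{2B(\phi)}{r}-\frac{2B(n\pi+\phi)\sin^2\phi}{r^3}.
\end{equation}
By \eqref{pt}, for $r\ge\rho>0$ and with constants depending on $\rho$,
\begin{equation}\label{fn}
|f_n|\lesssim\frac{|\phi|^3}{r}+\frac{\phi^2}{r^3}\lesssim r^{-5/2},\qquad |\partial_\phi f_n|\lesssim r^{-2}.
\end{equation}
By \eqref{far}, the distribution $J_t+z/r-\int_r^\infty f_n\,ds/s$ is independent of $r$. Averaging over $L<r<2L$ and letting $L\to\infty$ shows that it vanishes. Therefore $z_t=\zeta_r$ and $\zeta_t=z_r+h$, that is,
\[
\partial_\mp Z_\pm=h,\qquad h=f_n-\int_r^\infty f_n\frac{ds}{s}.
\]
The function $h$ is continuous for $r>0$, and $|h|\lesssim r^{-5/2}$ for $r\ge\rho$. Integration along characteristics gives
\begin{equation}\label{Z}
\begin{aligned}
Z_+(t,r)&=Z_+(0,t+r)+\int_r^{t+r}h(t+r-s,s)\,ds,\\
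Z_-(t,r)&=G(t-r)-\int_r^\infty h(t-r+s,s)\,ds.
\end{aligned}
\end{equation}
The second formula defines the radiation profile $G$ on $\R$. Both integrals are $O(r^{-3/2})$ for $r\ge1$, so their norms in $L^2(L,\infty)$ are $O(1/L)$ for $L\ge1$. It follows that $\|G\|_{L^2(-\infty,t-1)}\lesssim1$ for every $t$, and hence $\|G\|_{L^2(\R)}\lesssim1$.

We now show that a solution is close to $Q_n$ whenever little radiation is entering or leaving. For the uniformity in Theorem \ref{T2}, we need this for sequences of solutions.

\begin{prop}\label{comp}
Let $u_k$ be finite-energy solutions of degree $n$ with uniformly bounded energies, and let $t_k\to\infty$. Assume that, for every $a>0$,
\begin{equation}\label{quiet}
\int_{t_k-a}^\infty Z_{+,k}(0,r)^2\,dr+\int_{t_k-a}^{t_k+a}G_k(s)^2\,ds\longrightarrow0.
\end{equation}
Then the following hold.

\textup{(a)} $u_k(t_k+\cdot,\cdot)\to Q_n$ and $J_k(t_k+\cdot,\cdot)\to0$, locally uniformly in $\R\times(0,\infty)$. The first derivatives of $u_k(t_k+\cdot,\cdot)$ converge to those of $Q_n$ in $L^2$ on every compact horizontal or vertical segment of that half-plane.

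\textup{(b)} $\limsup_kE[u_k](t_k,\rho)\lesssim\rho^3$ for $\rho\le r_*$.

\textup{(c)} $\En[u_k](t_k)-\frac14\int_{-\infty}^{t_k}G_k^2\to\En[Q_n]$.
\end{prop}

\begin{proof}
Translate time by $t_k$. The first derivatives of $u_k$ and $J_k$ are bounded in $L^\infty_tL^2_\loc$, so these functions are locally equicontinuous. Along a subsequence they converge locally uniformly, to $u=n\pi+\phi$ and $J$. The limit $u$ solves \eqref{main} on $\R\times(0,\infty)$, satisfies \eqref{pt}, and has bounded energy.

The integrals in \eqref{Z} converge locally uniformly, by dominated convergence. The other terms tend to zero in $L^2$ on horizontal and vertical segments, by \eqref{quiet}. Thus $z_k$ and $\zeta_k$ converge in $L^2$ on such segments, and the limit satisfies
\begin{equation}\label{zl}
\frac{(r^2\phi)_r}{r}=z=\frac12\int_r^\infty\big[h(t+r-s,s)+h(t-r+s,s)\big]ds.
\end{equation}

We show that $\phi$ is static. For $r\ge1$, \eqref{zl} gives $|z|\lesssim r^{-3/2}$, and hence $|\phi|\lesssim r^{-3/2}$. Then \eqref{fn} improves to $|f_n|\lesssim r^{-11/2}$, so $|z|\lesssim r^{-9/2}$. Consequently
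\[
r^2\phi(t,r)=q(t)+O(r^{-5/2})
\]
uniformly in $t$, with $q$ bounded and continuous. By \eqref{far},
\[
(r^2\phi)_{tt}=(rz)_r-2z+rf_n.
\]
Averaging smoothly over $L<r<2L$ and letting $L\to\infty$, we find $q''=0$. Since $q$ is bounded on $\R$, it is constant.

Fix $\tau\in\R$ and $\rho>0$. Write $\delta\phi=\phi(\cdot+\tau,\cdot)-\phi$, and similarly for other functions. The function
\[
\mu(r)=\sup_{t\in\R,\ s\ge r}s^2|\delta\phi(t,s)|
\]
is bounded on $[\rho,\infty)$ and tends to zero at infinity. By \eqref{fn} and \eqref{zl}, we have $|\delta h|\lesssim r^{-4}\mu(r)$ and $|\delta z|\lesssim r^{-3}\mu(r)$ for $r\ge\rho$. Integrating $(r^2\delta\phi)_r=r\,\delta z$ from infinity gives
\[
\mu(r)\le C_\rho\int_r^\infty s^{-2}\mu(s)\,ds\qquad(r\ge\rho).
\]
By Gronwall's inequality, $\mu=0$.

So $u$ is a static solution of finite energy and degree $n$, and therefore $u=Q_n$. Also $J_r=-\phi_t=0$ and $|J|\lesssim r^{-1/2}$, so $J=0$. The limits do not depend on the subsequence. Since $r\phi_r=z-2\phi$ and $r\phi_t=\zeta+J$, part (a) follows.

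For (b), pass to the limit in \eqref{axis} using (a), and then let $a\to\infty$. By \eqref{Q},
\[
\limsup_kA[u_k](t_k,\rho)\lesssim\rho\,\big(Q_n(\rho)+\rho Q_n'(\rho)\big)^2\lesssim\rho^3.
\]

For (c), fix $L\ge1$. By (a) and (b), $E[u_k](t_k,L)$ tends to the energy of $Q_n$ in $\{r<L\}$. For $r\ge1$ we have $\Phi=\phi^2+O(r^{-2})$. Hence \eqref{iso}, \eqref{Z}, \eqref{quiet}, and (a) show that the energy of $u_k(t_k)$ in $\{r>L\}$ equals
\[
\frac14\int_{-\infty}^{t_k}G_k^2+O(1/L)+o(1).
\]
Let $k\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For a fixed solution, \eqref{quiet} holds along every sequence $t_k\to\infty$. Parts (a) and (b) give the convergence of $E(t,\rho)$, which completes (i). Part (c) gives
\begin{equation}\label{Einf}
\lim_{t\to\infty}\En[u](t)=\En[Q_n]+\frac14\int_\R G^2.
\end{equation}
Define
\[
\varphi(t,r)=\frac1{2r^2}\int_0^rs\,[G(t+s)-G(t-s)]\,ds.
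\]
For $G\in C_c^\infty$, differentiation shows that $\varphi$ solves the linear equation, and that its associated functions are
\[
Z_\pm=G(t\pm r),\qquad J=-\frac1{2r}\int_0^r[G(t+s)+G(t-s)]\,ds.
\]
By \eqref{iso} with $L\to0$, its energy is $\frac14\int G^2$. These facts extend to $G\in L^2$ by density. By Hardy's inequality, $r\varphi_t$ and $r\varphi_r$ tend to zero in $L^2(0,L)$ as $t\to\infty$. The values of $\varphi$ and of its function $J$ at $r=L$ also tend to zero.

Let $d=u-Q_n-\varphi$. By Proposition \ref{comp}(a) and (b), the part of the integral \eqref{res} over $r<L$ tends to zero for each fixed $L$. For the rest, apply \eqref{iso} to $d$. The boundary terms tend to zero, by (a). By \eqref{Z} and \eqref{Q}, the functions $Z_\pm$ associated with $d$ are, for $r\ge1$,
\[
Z_+(0,t+r)-G(t+r)+O(r^{-3/2})\qquad\text{and}\qquad O(r^{-3/2}).
\]
The upper limit of the integral in \eqref{res} is therefore $O(L^{-2})$, and $L$ is arbitrary.
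\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\ell=ru_1+(ru_0)'$ be the initial value of $w_+$. By hypothesis $\ell'$ is bounded for $r>R$. Since $\ell-n\pi\in L^2$, we have $\ell(r)\to n\pi$. By Lemma \ref{smooth}, $Y$ is continuous for $r>0$, $t+r>R$. Put
\[
y=1+\sup_{r>R}|\ell'|+\sup_{0<r\le1}|Q_n'+2Q_n/r|,
\]
which is finite by \eqref{Q}. We claim that, for each $\rho\le r_*$, there is $T'\ge R$ such that
\begin{equation}\label{claim}
|Y(t,\rho)|\le y\qquad\text{for all }t\ge T'.
\end{equation}

Equation \eqref{null} implies $\partial_-(\partial_tw_++\frac12F)=-\frac12\partial_+F$. Hence, for $t+r>R$,
\begin{align*}
w_+(t,r)&=\ell(t+r)-\int_r^{t+r}F(t+r-s,s)\,ds,\\
(\partial_tw_++\tfrac12F)(t,r)&=\ell'(t+r)-\tfrac12F(0,t+r)-\frac12\int_r^{t+r}(\partial_+F)(t+r-s,s)\,ds.
\end{align*}
For $s\ge\rho$ we have $|F|\le C_\rho s^{-3/2}$. Moreover, $\partial_+F$ is a continuous function of $(s,u,w_+)$, bounded by $C_\rho s^{-2}(1+|w_+|)$.

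Take $r=\rho$ and $t=t_k\to\infty$. By Proposition \ref{comp}(a) and dominated convergence, the first formula shows that $w_+\to(sQ_n)'$ at each fixed radius $s\ge\rho$ on the incoming ray. The integral in the second formula then converges to the corresponding integral for $Q_n$. This gives
\[
\partial_tw_+(t_k,\rho)=\ell'(t_k+\rho)+o(1).
\]
The function $Y$ associated with $Q_n$ is $Q_n'+2Q_n/r$. Therefore $\limsup_k|Y(t_k,\rho)|\le y-1$, which proves \eqref{claim}.

Now choose $\rho\le r_*$ with $\rho^{1/2}y\le\eta_0$, and apply Proposition \ref{crit} with $\eta=\eta_0$ and $W=(T'+\rho,\infty)$. Here $\alpha(\rho,W)\le\rho^{-1}\En[u](0)^{1/2}$. We obtain $E(t,r)\le Cr^3$ and $|u|\le Cr$ for $r\le\rho$ and $t\ge T$, where $C$ and $T-T'$ depend only on $\rho$ and the energy. For $r>\rho$, the bound \eqref{rate} follows from the bound on the total energy. Lemma \ref{smooth} with $I=(T,\infty)$ gives smoothness.

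It remains to prove the uniform statement. Suppose that the data equal $(n\pi,0)$ for $r>R$ and have energy at most $K$. Only finitely many degrees are possible, so we may fix $n$. As $\ell'=0$ for $r>R$, the numbers $y$ and $\rho$ are then fixed as well. We must show that $T'-R$ in \eqref{claim} can be chosen uniformly.

Otherwise, there are such admissible solutions $u_k$, with radii $R_k$, and times $t_k$ for which
\[
L_k:=t_k-R_k\to\infty,\qquad |Y_k(t_k,\rho)|>y.
\]
Note that $Z_{+,k}(0,r)=0$ for $r>R_k$, and that $\|G_k\|_{L^2}\lesssim1$. Divide the middle third of $(R_k,t_k)$ into intervals of length comparable to $L_k^{1/2}$. On one of them, $\int G_k^2\lesssim L_k^{-1/2}$. Within unit distance of its center, choose a time $s_k$ from which the energy inequality holds.

Condition \eqref{quiet} is satisfied along $s_k$. By \eqref{Einf}, the energy inequality, and Proposition \ref{comp}(c),
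\[
\En[Q_n]+\frac14\int_\R G_k^2\le\En[u_k](s_k)=\En[Q_n]+\frac14\int_{-\infty}^{s_k}G_k^2+o(1).
\]
Thus $\int_{s_k}^\infty G_k^2\to0$. Since $t_k-s_k\to\infty$, condition \eqref{quiet} also holds along $t_k$. The proof of \eqref{claim} now applies to the sequence $(u_k,t_k)$ and gives $\limsup_k|Y_k(t_k,\rho)|\le y-1$. This contradiction completes the proof.
\end{proof}

\end{document}
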